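\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Xo}{X^{\circ}}

\begin{document}
\title{A Converse to the Conjecture of Candelas and de la Ossa}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ricci-flat K\"ahler metrics on smoothings and on crepant resolutions of a Calabi-Yau variety are known to converge to the variety in the Gromov-Hausdorff topology. We prove the converse, without assuming that the approximating manifolds are complex. A closed Ricci-flat manifold which is close to a Calabi-Yau variety of the same dimension, and which is spin compatibly with it, is K\"ahler, and it is a crepant resolution of a small deformation of the variety. Arbitrary canonical singularities are allowed, and Ricci flatness can be weakened to bounded Ricci curvature and nonnegative scalar curvature. The main step shows that parallel spinors on a singular limit persist on the approximating manifolds. It also applies to the holonomy groups $G_2$ and ${\rm Spin}(7)$.
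\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Calabi-Yau variety} we mean a normal projective variety $X_0$ of dimension $n\geq 3$ with canonical singularities, such that $\mathcal{K}_{X_0}\cong\mathcal{O}_{X_0}$ and $H^q(X_0,\mathcal{O}_{X_0})=0$ for $0<q<n$. For simply connected threefolds the last condition is automatic. A smooth Calabi-Yau variety is a \emph{Calabi-Yau manifold}. By \cite{Ya} and \cite{EGZ}, each ample real class on $X_0$ contains a unique Ricci-flat K\"ahler form $\omega$ which has bounded local potentials and is smooth on the regular part $\Xo$. Let $(X,d_X)$ be the metric completion of $(\Xo,\omega)$. It is compact and homeomorphic to $X_0$ (see \cite{GSS}, and \cite{DS} \cite{So2} \cite{Sz} for earlier cases).

Algebraic geometry removes the singularities of $X_0$ in two ways which keep the canonical bundle trivial: by a smoothing, or by a crepant resolution. Passing from one to the other is an \emph{extremal transition}. Candelas and de la Ossa \cite{Ca} conjectured that such a transition is continuous for the Ricci-flat metrics. Rong and Zhang \cite{RZ1} \cite{RZ2} proved that both sides converge to $X$ in the Gromov-Hausdorff topology. The limit was then studied in \cite{So1} \cite{DS} \cite{HS}. These results led to the picture, proposed in \cite{RZ1}, of a web of Ricci-flat manifolds joined to each other along singular spaces.

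This paper is about the converse question.
\begin{quote}
\emph{Does every Ricci-flat manifold near $X$ come from deforming and resolving $X_0$?}
\end{quote}
A priori such a manifold has no complex structure, and its topology is unknown. So the question is tied to the old problem of finding compact Ricci-flat manifolds with generic holonomy (cf. \cite{Be}), for which desingularization is the most natural method to try.

When the limit is smooth, special holonomy is known to be preserved. This is due to Koiso \cite{Ko}, M. Wang \cite{Wa}, Dai, Wang and Wei \cite{DWW}, Nordstr\"om \cite{No}, and Ammann, Kr\"oncke, Weiss and Witt \cite{AKWW}. Moreover, by \cite{DWW} no nearby metric has positive scalar curvature (see also \cite{Has}). The proofs rest on unobstructed deformation theory on one fixed manifold, which is not available when the topology changes. For singular limits, the results we know of concern real dimension four, where the singularities are isolated orbifold points (cf. \cite{Na} \cite{Bi} \cite{BK} \cite{Oz}). If the approximating manifolds are assumed to be K\"ahler and polarized, their relation to the limit is described by Donaldson and Sun \cite{DS} and by Liu and Sz\'ekelyhidi \cite{LS}.

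We use the following setting. A sequence $(M_k,g_k)$ \emph{desingularizes} a compact metric space $X$ if the two conditions below hold.
\begin{itemize}
\item[(D1)] The $M_k$ are closed connected manifolds of dimension $m\geq3$, $|\Ric_{g_k}|\leq\Lambda$ for a constant $\Lambda$, and $(M_k,g_k)\stackrel{d_{GH}}{\longrightarrow}X$.
\item[(D2)] A connected open set $\Xo\subset X$ is a smooth Riemannian $m$-manifold $(\Xo,g)$, and $X\setminus\Xo$ has zero $m$-dimensional measure and zero capacity. Zero capacity means that there are $\chi_j\in C_c^\infty(\Xo)$ with $0\leq\chi_j\leq1$ and $\|d\chi_j\|_{L^2}\to0$, which equal $1$ on any given compact subset of $\Xo$ for large $j$.
\end{itemize}
For a Calabi-Yau variety, (D2) always holds with $m=2n$. By \cite{An} \cite{Co} \cite{CC}, there are domains $U_k$ exhausting $\Xo$, and embeddings $F_k:U_k\to M_k$ realizing the Gromov-Hausdorff convergence, such that
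\begin{equation}\label{conv}
F_k^*g_k\to g\ \text{ in } C^{1,\alpha}_{loc}(\Xo),\qquad \Vol(M_k)\to\Vol(\Xo).
\end{equation}
Given a spin structure on $\Xo$, we call the sequence \emph{spin over $X$} if the $M_k$ have spin structures whose pull-backs by $F_k$ agree with it on each compact subset of $\Xo$, for large $k$. On a Calabi-Yau variety we always use the spin structure defined by the holomorphic volume form. Finally, Perelman's invariant \cite{Pe} of a closed Riemannian manifold is
$$\lambda(g)=\inf\Big\{\int_M(4|df|^2+\Scal_g f^2)\ \Big|\ \int_Mf^2=1\Big\}.$$
It is nonnegative if $\Scal_g\geq0$. Our first result answers the question for spin manifolds.

\begin{theorem}\label{t1}
Let $X_0\subset\mathbb{CP}^N$ be a Calabi-Yau $n$-variety, and let $X$ be the completion of its Ricci-flat metric in any ample real class. Let $(M_k,g_k)$ be closed connected Riemannian $2n$-manifolds with uniformly bounded Ricci curvature, which converge to $X$ in the Gromov-Hausdorff topology and are spin over $X$. Then $\lambda(g_k)\leq0$ for large $k$.

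Suppose that $\lambda(g_k)\geq0$ for all $k$, which is the case if $g_k$ is Ricci-flat or has nonnegative scalar curvature. Then the following hold for large $k$.
\begin{itemize}
\item[i)] The metric $g_k$ is Ricci-flat and K\"ahler for a complex structure $J_k$, and $(M_k,J_k)$ is a Calabi-Yau manifold. The structures $F_k^*J_k$ converge to the complex structure of $\Xo$.
\item[ii)] There is a morphism $\pi_k:M_k\to\mathbb{CP}^N$ which is a crepant resolution of its image $Y_k$. The $Y_k$ are Calabi-Yau varieties, and they converge to $X_0$ in the Hilbert scheme.
\end{itemize}
\end{theorem}

The spin hypothesis is implied by conclusion i), so it is a necessary and sufficient condition. The two sides of an extremal transition are the cases $M_k=Y_k$ and $Y_k=X_0$ of ii).

As an example, let $X_0=\{z_3A+z_4B=0\}\subset\mathbb{CP}^4$, where $A$ and $B$ are general quartics. Its regular part is simply connected, and its sixteen nodes are the intersection of two plane quartics. By the Cayley-Bacharach theorem, any fifteen of them impose independent conditions on quintics. So a nearby singular quintic with fewer than sixteen nodes is factorial (cf. \cite{Cy}) and has no projective small resolution. Hence every Ricci-flat spin $6$-manifold close enough to $X$ is a smooth quintic, or a small resolution of a quintic with sixteen nodes.

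Our second result is the analogue of i) for other holonomy groups. We say that $X$ has \emph{isolated conical singularities} if $X\setminus\Xo$ is finite, and each of its points has a punctured neighborhood which is bi-Lipschitz diffeomorphic to a truncated cone over a closed manifold.

\begin{theorem}\label{t2}
Let $(M_k,g_k)$ satisfy {\rm (D1)} and be spin over $X$. Assume one of the following.
\begin{itemize}
\item[i)] $m=7$, and $X$ is an orbifold or has isolated conical singularities. Its smooth part $\Xo$ is connected and has no nonzero parallel vector field. The metric and the spin structure of $\Xo$ come from a torsion-free $G_2$-structure.
\item[ii)] $m$ is even, the convergence is non-collapsed, and the regular set $\Xo$ of $X$ is a smooth Riemannian manifold. It has nonzero parallel spinors, and all of them have the same chirality.
\end{itemize}
Then $\lambda(g_k)\leq0$ for large $k$. If $\lambda(g_k)\geq0$ for all $k$, then for large $k$ the metric $g_k$ is Ricci-flat and has as many independent parallel spinors as $\Xo$.
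\end{theorem}

Case i) contains the orbifolds $T^7/\Gamma$ used by Joyce \cite{Jo} to construct metrics with holonomy $G_2$. Case ii) contains limits with holonomy ${\rm Spin}(7)$ or ${\rm Sp}(l)$, whatever their singularities.

\begin{remark}
We say nothing about manifolds which are not spin over $X$. Already for asymptotically locally Euclidean $4$-manifolds, this is the difficult case of a question in \cite{BKN}. In Theorem \ref{t1} the limit is assumed to be a variety, and in Theorem \ref{t2} i) its singularities are restricted. We also do not decide whether the web of Calabi-Yau threefolds is connected.
\end{remark}

We now explain the proofs. A parallel spinor on $\Xo$ produces a small eigenvalue $\tau_k$ of the Dirac operator on $M_k$, and the problem is to show that $\tau_k$ is exactly zero. If the parallel spinors have a single chirality, this follows because nonzero eigenvalues pair the two chiralities. This mechanism is classical (compare \cite{AS} for bounded sectional curvature). It gives nothing for Calabi-Yau threefolds or for $G_2$. There we use an integral identity which involves a \emph{closed} form on $M_k$. If this form is $L^2$-close to $\omega$, the identity yields $|\tau_k|\leq o(1)|\tau_k|$. No analysis of bubbles and no rate of convergence is needed. The pointwise algebra behind the identity is familiar from the spinorial description of ${\rm SU}(3)$- and $G_2$-structures \cite{ACFH}.

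Call a real form $\alpha$ on $\Xo$ \emph{approximable} if there are smooth closed real forms $\alpha_k$ on $M_k$ which converge to $\alpha$ in $L^2$, in the sense defined in Section 2. The main step is the following theorem.

\begin{theorem}\label{t3}
Let $(M_k,g_k)$ desingularize $X$ and be spin over $X$, with $\lambda(g_k)\geq0$. Let $P\neq0$ be the space of complex parallel spinors on $\Xo$. Assume one of the following.
\begin{itemize}
\item[a)] $m$ is even, and all elements of $P$ have the same chirality.
\item[b)] $m=2n$, the metric and spin structure come from a torsion-free ${\rm SU}(n)$-structure, $\dim P=2$, and the K\"ahler form $\omega$ is approximable.
\item[c)] $m=7$, the metric and spin structure come from a torsion-free $G_2$-structure, $\dim P=1$, and the $G_2$-form $\phi$ is approximable.
\end{itemize}
Then for large $k$ the harmonic spinors on $M_k$ are parallel, and they form a space of dimension $\dim P$.
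\end{theorem}

Approximability is the topological input. It fails for the parallel forms of general flat limits with twisted gluing, so it has to be checked, and for a variety we obtain it from a projective embedding. The same embedding is then perturbed into the morphism $\pi_k$, following the method of correcting approximately holomorphic sections in \cite{DS}.

Theorem \ref{t1} has the following consequences.

\begin{corollary}\label{c1}
Let $X_0\subset\mathbb{CP}^N$ and $X$ be as in Theorem \ref{t1}.
\begin{itemize}
\item[i)] Assume that $H^1(\Xo,\mathbb{Z}_2)=0$, as is the case for simply connected conifolds. For any $\Lambda>0$ and any neighborhood $\mathcal{U}$ of $X_0$ in the Hilbert scheme, there is $\epsilon>0$ with the following property. Every closed connected spin $2n$-manifold $(M,g_M)$ with
$$|\Ric|\leq\Lambda,\qquad \Scal\geq0,\qquad d_{GH}(M,X)<\epsilon$$
is a Ricci-flat K\"ahler Calabi-Yau manifold, and it is a crepant resolution of a member of $\mathcal{U}$.
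\item[ii)] Assume that $X_0$ is $\mathbb{Q}$-factorial and terminal. If $X$ is a limit of Ricci-flat $2n$-manifolds which are spin over $X$, then $X_0$ is smoothable.
\end{itemize}
\end{corollary}

For instance, a general hypersurface of degree $7$ in $\mathbb{P}(1,1,1,1,1,2)$ has simply connected regular part and one singular point $\mathbb{C}^4/\{\pm1\}$, which is terminal and rigid. It is therefore not a limit of Ricci-flat spin $8$-manifolds.

Section 2 collects estimates which are uniform in $k$. Theorem \ref{t3} is proved in Section 3. Section 4 constructs closed forms on $M_k$ from forms on $X$. The remaining results are proved in Section 5.

\section{A Priori Estimates}

Clifford multiplication by a vector $v$ is skew-Hermitian, with $v\cdot v=-|v|^2$. Hermitian products are linear in the first variable. The Dirac operator is $D=\sum e_j\cdot\nabla_j$, where $\{e_j\}$ is a local orthonormal frame. We write $\|\cdot\|$ for the $L^2$-norm, and $C$ for constants independent of $k$. See \cite{LM} for the spin geometry used below.

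The first estimate uses the refined Kato inequality, as in \cite{Hi}.

\begin{lemma}\label{kato}
On a closed spin $m$-manifold with $\lambda(g)\geq0$, every spinor satisfies
$$\|\nabla\psi\|^2\leq(2m+1)\|D\psi\|^2.$$
\end{lemma}

\begin{proof}
The Lichnerowicz formula, and the definition of $\lambda(g)$ applied to $|\psi|$, give
$$\|D\psi\|^2=\int\Big(|\nabla\psi|^2+\frac{\Scal}{4}|\psi|^2\Big)\geq\int\big(|\nabla\psi|^2-|d|\psi||^2\big).$$
At a point where $|\psi|$ is differentiable, choose the frame so that $e_j|\psi|=0$ for $j\geq2$. Put $y=\sum_{j\geq2}|\nabla_j\psi|^2$. Since $|d|\psi||\leq|\nabla_1\psi|$, we have $y\leq|\nabla\psi|^2-|d|\psi||^2$, and so $\int y\leq\|D\psi\|^2$. The definition of $D$ gives $|\nabla_1\psi|^2\leq2|D\psi|^2+2(m-1)y$. Hence $|\nabla\psi|^2\leq2|D\psi|^2+(2m-1)y$, and we integrate.
\end{proof}

From now on $(M_k,g_k)$ desingularizes $X$ and is spin over $X$. The Ricci curvatures and diameters are bounded, and the volumes are bounded below. So the Sobolev inequality $\|f\|_{L^{2m/(m-2)}}\leq C(\|df\|+\|f\|)$ holds on $M_k$ with a uniform constant (cf. \cite{Cr}).

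\begin{lemma}\label{moser}
Let $L_k$ be Hermitian line bundles on $M_k$, with unitary connections of uniformly bounded curvature. Let $\mathcal{D}_k$ be the Dirac operator twisted by $L_k$. Then every smooth $L_k$-valued spinor $u$ satisfies
$$\|\nabla u\|\leq\|\mathcal{D}_ku\|+C\|u\|,\qquad \sup|u|\leq C\big(\|u\|+\|\mathcal{D}_ku\|_{L^{2m}}\big).$$
\end{lemma}

\begin{proof}
We have $\mathcal{D}_k^2=\nabla^*\nabla+\mathcal{R}_k$ with $|\mathcal{R}_k|\leq C$, which gives the first inequality. Put $f=\mathcal{D}_ku$. For $q\geq2$, pair the equation $\nabla^*\nabla u+\mathcal{R}_ku=\mathcal{D}_kf$ with $|u|^{q-2}u$ and integrate by parts. This gives
$$\int|u|^{q-2}|\nabla u|^2\leq C\int|u|^q+Cq\int|f||u|^{q-2}|\nabla u|.$$
Take $A>\|f\|_{L^{2m}}$ and $w=\max\{|u|,A\}$. By the Cauchy-Schwarz and Kato inequalities,
$$\int|dw^{q/2}|^2\leq Cq^4\int\big(1+A^{-2}|f|^2\big)w^q.$$
The function in brackets is bounded in $L^m$, and $m>m/2$. So Moser iteration gives $\sup w\leq C\|w\|\leq C(\|u\|+A)$.
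\end{proof}

Over a compact set $K\subset\Xo$ and for large $k$, we use $F_k$ to identify tensors on $M_k$ with tensors on $\Xo$. We identify spinors in the same way, by the isometry of \cite{BG}. By (\ref{conv}), the Clifford multiplications and the spin connections converge uniformly on $K$. The volume of $M_k\setminus F_k(K)$ is arbitrarily small when $K$ and then $k$ are large.

We say that sections $u_k$ on $M_k$ \emph{converge in $L^2$} to a section $u$ on $\Xo$ if $F_k^*u_k\to u$ in $L^2_{loc}$ and $\|u_k\|\to\|u\|<\infty$. Inner products pass to such limits. The next lemma applies to spinors. It also applies to spinors twisted by line bundles $L_k$ which agree with a fixed bundle with connection on each $K$, for large $k$.

\begin{lemma}\label{compact}
If $\|u_k\|+\|\nabla u_k\|\leq C$, then a subsequence converges in $L^2$ to a section $u$. Along it, $\nabla u_k\to\nabla u$ weakly in $L^2_{loc}$, and $\|\nabla u\|\leq\liminf\|\nabla u_k\|$. Moreover, $u$ is a $W^{1,2}$-limit of smooth sections with compact support in $\Xo$.
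\end{lemma}

\begin{proof}
Rellich's theorem gives the local convergence. By the Kato and Sobolev inequalities, $u_k$ is bounded in $L^{2m/(m-2)}$. So its $L^2$-norm on $M_k\setminus F_k(K)$ is uniformly small for large $K$, and $\|u_k\|\to\|u\|$.

The bounded sections $u\min\{1,A/|u|\}$ converge to $u$ in $W^{1,2}$ as $A\to\infty$. A bounded section $v\in W^{1,2}$ is the limit of $\chi_jv$, since $\|d\chi_j\|\to0$. These have compact support and can be mollified.
\end{proof}

\section{Proof of Theorem \ref{t3}}

Let $r=\dim P$, which is finite since $\Xo$ is connected. Let $D_k$ be the Dirac operator of $M_k$, and let $\mu_{k,1}\leq\mu_{k,2}\leq\cdots$ be the eigenvalues of $D_k^2$. Denote by $E_k$ the span of the first $r$ eigenspinors.

\begin{lemma}\label{small}
Under the hypotheses of Theorem \ref{t3}, we have $\mu_{k,r}\to0$ and $\liminf\mu_{k,r+1}>0$. Orthonormal bases of $E_k$ subconverge in $L^2$ to orthonormal bases of $P$, and $\sup|\psi|\leq C\|\psi\|$ for $\psi\in E_k$.
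\end{lemma}

\begin{proof}
For $\psi\in P$, regard $\chi_j\psi$ as a spinor on $M_k$. Then
$$\limsup_{k\to\infty}\|D_k(\chi_j\psi)\|\leq\|d\chi_j\|\sup|\psi|.$$
Letting $j\to\infty$, the min-max principle gives $\mu_{k,r}\to0$.

By Lemmas \ref{kato} and \ref{compact}, orthonormal spinors $\psi$ on $M_k$ with $\|D_k\psi\|\to0$ subconverge to orthonormal elements of $P$. There are at most $r$ of these. This proves the claims about $\mu_{k,r+1}$ and about bases.

In particular, $E_k$ is invariant under $D_k$ for large $k$. Let $A_k$ be the maximum of $\sup|\psi|$ on the unit sphere of $E_k$. Lemma \ref{moser} gives $A_k\leq C(1+\sqrt{\mu_{k,r}}A_k)$, so $A_k$ is bounded.
\end{proof}

If $m$ is even, then $E_k=E_k^+\oplus E_k^-$ splits by chirality. By the lemma, these summands have the same dimensions as $P^+$ and $P^-$ for large $k$.

The identity below is where closed forms enter.

\begin{lemma}\label{identity}
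Let $\alpha$ be a closed real form of degree $2$ or $3$ on a closed spin manifold. Then any two spinors $\psi,\psi'$ satisfy
\begin{equation}\label{id}
\int\sum_j\Big(\langle\nabla_j\psi,(e_j\wedge\alpha)\cdot\psi'\rangle+\langle(e_j\wedge\alpha)\cdot\psi,\nabla_j\psi'\rangle\Big)=0.
\end{equation}
\end{lemma}

\begin{proof}
Real forms of degree $3$ or $4$ act on spinors by Hermitian operators. Since $d\alpha=\sum e_j\wedge\nabla_j\alpha$, the divergence of the complex vector field $\sum_j\langle(e_j\wedge\alpha)\cdot\psi,\psi'\rangle e_j$ is the sum of $\langle d\alpha\cdot\psi,\psi'\rangle$ and the integrand in (\ref{id}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
It suffices to show that $D_k$ vanishes on $E_k$ for large $k$. Indeed, then $\ker D_k=E_k$ by Lemma \ref{small}, and its elements are parallel by Lemma \ref{kato}.

\medskip
\noindent\emph{Case a).} The operator $D_k$ preserves $E_k$ and interchanges $E_k^+$ and $E_k^-$. One of these is zero.

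\medskip
\noindent\emph{Case b).} The spinor bundle of $\Xo$ is $\bigoplus_q\Lambda^{0,q}$. The space $P$ is the sum of the line $P_0$ of parallel sections of $\Lambda^{0,0}$ and the line $P_n$ of parallel sections of $\Lambda^{0,n}$. If $n$ is even we are in case a). So let $n$ be odd, and note that $n\geq3$.

The form $\omega$ acts on $\Lambda^{0,q}$ as $\sqrt{-1}(2q-n)$. A vector $v$ maps $\Lambda^{0,0}$ to $\Lambda^{0,1}$, and $\Lambda^{0,n}$ to $\Lambda^{0,n-1}$. In the Clifford algebra, $v\wedge\omega=\frac12(v\cdot\omega+\omega\cdot v)$. Hence, with $c=\sqrt{-1}(n-1)$,
\begin{equation}\label{alg}
(v\wedge\omega)\cdot\psi=-c\,v\cdot\psi\quad(\psi\in P_0),\qquad
(v\wedge\omega)\cdot\psi'=c\,v\cdot\psi'\quad(\psi'\in P_n).
\end{equation}

The spaces $E_k^\pm$ are lines, and $D_k$ is self-adjoint. So we can choose $\psi_k\in E_k^+$ and $\psi_k'\in E_k^-$ of unit norm with
$$D_k\psi_k=\tau_k\psi_k',\qquad D_k\psi_k'=\tau_k\psi_k,\qquad\tau_k\geq0.$$
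Suppose that $\tau_k>0$ along a subsequence. We may assume that $\psi_k$ and $\psi_k'$ converge in $L^2$ to elements of $P_0$ and $P_n$. Let $\alpha_k$ be closed $2$-forms converging to $\omega$, and define spinor-valued $1$-forms by
$$\zeta_k(v)=(v\wedge\alpha_k)\cdot\psi_k+c\,v\cdot\psi_k,\qquad
\zeta_k'(v)=(v\wedge\alpha_k)\cdot\psi_k'-c\,v\cdot\psi_k'.$$
The spinors are uniformly bounded, by Lemma \ref{small}. So (\ref{alg}) shows that $\zeta_k$ and $\zeta_k'$ tend to zero in $L^2_{loc}$. They are bounded pointwise by $C(|\alpha_k|+1)$, whose $L^2$-norm outside a large compact subset of $\Xo$ is uniformly small. Thus $\|\zeta_k\|+\|\zeta_k'\|\to0$.

Since $\bar c=-c$ and vectors are skew-Hermitian,
\begin{align*}
\int\sum_j\langle\nabla_j\psi_k,c\,e_j\cdot\psi_k'\rangle&=c\int\langle D_k\psi_k,\psi_k'\rangle=c\,\tau_k,\\
\int\sum_j\langle-c\,e_j\cdot\psi_k,\nabla_j\psi_k'\rangle&=c\int\langle\psi_k,D_k\psi_k'\rangle=c\,\tau_k.
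\end{align*}
Therefore (\ref{id}) for $\alpha_k,\psi_k,\psi_k'$ becomes
$$2c\,\tau_k+\int\langle\nabla\psi_k,\zeta_k'\rangle+\int\langle\zeta_k,\nabla\psi_k'\rangle=0.$$
By Lemma \ref{kato}, both $\|\nabla\psi_k\|$ and $\|\nabla\psi_k'\|$ are at most $\sqrt{2m+1}\,\tau_k$. We obtain
$$2(n-1)\tau_k\leq\sqrt{2m+1}\,\big(\|\zeta_k\|+\|\zeta_k'\|\big)\,\tau_k,$$
which is impossible for large $k$.

\medskip
\noindent\emph{Case c).} For $\psi\in P$ and a vector $v$ we have $\phi\cdot\psi=7\varepsilon\psi$ and $\phi\cdot v\cdot\psi=-\varepsilon\,v\cdot\psi$, where the sign $\varepsilon=\pm1$ depends on conventions. Since $v\wedge\phi=\frac12(v\cdot\phi-\phi\cdot v)$, it follows that
$$(v\wedge\phi)\cdot\psi=4\varepsilon\,v\cdot\psi.$$
The line $E_k$ is spanned by a spinor of unit norm with $D_k\psi_k=\tau_k\psi_k$, $\tau_k\in\mathbb{R}$. Let $\alpha_k$ be closed $3$-forms converging to $\phi$, and put $\zeta_k(v)=(v\wedge\alpha_k)\cdot\psi_k-4\varepsilon\,v\cdot\psi_k$. As before, $\|\zeta_k\|\to0$. Now (\ref{id}) with $\psi=\psi'=\psi_k$ gives
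$$8|\tau_k|\leq2\|\zeta_k\|\,\|\nabla\psi_k\|\leq2\sqrt{15}\,\|\zeta_k\|\,|\tau_k|.$$
So $\tau_k=0$ for large $k$.
\end{proof}

\section{An Approximation Theorem for Closed Forms}

A nearly closed form on $M_k$ need not be near a closed one, because the Hodge Laplacian may have small nonzero eigenvalues. We avoid this problem by pulling back closed forms from a fixed Euclidean domain.

\begin{lemma}\label{maps}
Let $\Phi:X\to\mathbb{R}^l$ be Lipschitz, and smooth on $\Xo$. Then there are smooth maps $\Phi_k:M_k\to\mathbb{R}^l$ with uniformly bounded Lipschitz constants, such that $\Phi_k\circ F_k=\Phi$ on each compact subset of $\Xo$ for large $k$. The images $\Phi_k(M_k)$ converge to $\Phi(X)$ in the Hausdorff distance.
\end{lemma}

\begin{proof}
Fix compact sets $K\subset{\rm int}\,K'\subset K'\subset\Xo$. The ratio $d_{g_k}(F_kx,F_ky)/d_X(x,y)$ tends to $1$, uniformly for $x\neq y$ in $K'$. For nearby points this follows from (\ref{conv}), and for the other points from the Gromov-Hausdorff convergence. So for large $k$, the Lipschitz constant of $\Phi\circ F_k^{-1}$ on $F_k(K')$ is at most twice that of $\Phi$. Extend each component to $M_k$ with the same Lipschitz constant. Then smooth the extension without changing it on $F_k(K)$, at the cost of another factor $2$.

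Now let $K=K_k$ exhaust $\Xo$ slowly. The sets $K_k\subset X$ and $F_k(K_k)\subset M_k$ are $\epsilon_k$-dense with $\epsilon_k\to0$, which gives the last assertion.
\end{proof}

\begin{theorem}\label{approx}
Let $\alpha$ be a bounded closed real form on $\Xo$. Suppose that, in the sense of distributions on $\Xo$,
\begin{equation}\label{tame}
\alpha=\Phi^*\beta+d\eta+\gamma,
\end{equation}
where $\Phi$ is as in Lemma \ref{maps}, $\beta$ is a smooth closed form on a neighborhood of $\Phi(X)$, $\eta$ is a bounded form, and $\gamma$ is a bounded closed form with compact support in $\Xo$. Then $\alpha$ is approximable.
\end{theorem}

\begin{proof}
For large $k$ the forms $\Phi_k^*\beta$ are defined, closed and uniformly bounded. They agree with $\Phi^*\beta$ on any given compact subset of $\Xo$, so they converge to it in $L^2$.

By (\ref{tame}), $d\eta$ is bounded. Hence
$$\|d(\chi_j\eta)-d\eta\|\leq\sup|\eta|\,\|d\chi_j\|+\|(1-\chi_j)d\eta\|\longrightarrow0.$$
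The closed form $d(\chi_j\eta)+\gamma$ has compact support in $\Xo$. We move it to $M_k$ by $F_k$, extend it by zero, and add $\Phi_k^*\beta$. If $j=j(k)$ tends to infinity slowly, the resulting weakly closed forms converge to $\alpha$ in $L^2$. Running the Hodge heat flow on $M_k$ for a sufficiently short time makes them smooth and keeps them closed.
\end{proof}

To apply the theorem to varieties we recall two facts. Let $X_0$, $\omega$ and $X$ be as in Theorem \ref{t1}.
\begin{itemize}
\item The completion $X$, with the volume measure of $\omega$ extended by zero, is a compact non-collapsed ${\rm RCD}(0,2n)$ space homeomorphic to $X_0$ (\cite[Corollary 1.2]{GSS}; see also \cite{Sz}).
\item The set $X\setminus\Xo$ has zero capacity, since $\omega$ has bounded local potentials (cf. \cite{So2} \cite{Sz}).
\end{itemize}
In particular (D2) holds.

\begin{lemma}\label{kahler}
Every projective embedding of $X_0$ is Lipschitz with respect to $d_X$, and $\omega$ has the form (\ref{tame}).
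\end{lemma}

\begin{proof}
Let $u$ be a bounded function on an open set $W\subset X$, which is smooth on $W\cap\Xo$ and has constant Laplacian there. Test the equation with $\rho^2\chi_j^2u$, where $\rho$ is a Lipschitz function with compact support in $W$. Letting $j\to\infty$, we find that $u\in W^{1,2}_{loc}(W)$. Since $\|d\chi_j\|\to0$, the equation then holds weakly on all of $W$. On an RCD space, a $W^{1,2}_{loc}$ function with bounded Laplacian is locally Lipschitz (cf. \cite{Ji}).

This applies to the real and imaginary parts of local holomorphic functions, so projective embeddings are Lipschitz. It also applies to the bounded local potentials of $\omega$.

An ample real class is a positive combination of very ample classes. Hence
$$\omega=\sum_a t_a\Phi_a^*\omega_{FS}+dd^c\varphi,$$
where $t_a>0$, the $\Phi_a$ are projective embeddings, and $\varphi$ is bounded. Locally, $\varphi$ is the difference of a potential of $\omega$ and a smooth function of the $\Phi_a$. So $\varphi$ is Lipschitz, and $\eta=d^c\varphi$ is bounded. Embed the product of the projective spaces in some $\mathbb{R}^l$, and let $\Phi=(\Phi_a)$. We take $\gamma=0$, and we let $\beta$ be the pull-back of $\sum t_a\omega_{FS}$ by the retraction of a tubular neighborhood.
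\end{proof}

\begin{lemma}\label{g2}
In case {\rm i)} of Theorem \ref{t2}, the $G_2$-form $\phi$ has the form (\ref{tame}).
\end{lemma}

\begin{proof}
Suppose first that $X$ is an orbifold. Finitely many smooth orbifold functions define an injective map $\Phi:X\to\mathbb{R}^l$. By the continuity of \v{C}ech cohomology, the class of $\phi$ in $H^3(X,\mathbb{R})$ is the pull-back of the class of a closed form $\beta$ on a neighborhood of $\Phi(X)$. By de Rham's theorem for orbifolds, $\phi-\Phi^*\beta=d\eta$ for a smooth orbifold form $\eta$.

Near a conical point with link $\Sigma$, write $\phi=dr\wedge a(r)+b(r)$, where $a(r)$ and $b(r)$ are forms on $\Sigma$. Since $\phi$ is bounded, $|a(r)|\leq Cr^2$ and $|b(r)|\leq Cr^3$ in a fixed metric on $\Sigma$. Since $\phi$ is closed, $\partial_rb=d_\Sigma a$. So $\eta_0=\int_0^ra(s)\,ds$ is bounded in the cone metric, and $d\eta_0=\phi$ weakly. Let $\eta$ be the sum of these primitives, each multiplied by a cut-off function which equals $1$ near the singular point. Then (\ref{tame}) holds with $\beta=0$ and $\gamma=\phi-d\eta$.
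\end{proof}

\section{Proofs of Theorem \ref{t1}, Theorem \ref{t2} and Corollary \ref{c1}}

A metric with a nonzero parallel spinor is Ricci-flat, and so it has $\lambda=0$. Thus in both theorems the inequality $\lambda(g_k)\leq0$ follows by applying the remaining assertions to a subsequence with $\lambda(g_k)>0$. We assume from now on that $\lambda(g_k)\geq0$.

\begin{proof}[Proof of Theorem \ref{t2}]
In case i), condition (D2) holds because the singular set is finite, or is an orbifold singular set of codimension at least $2$. The spinor bundle of $\Xo$ is the sum of a trivial line and the complexified tangent bundle, so $\dim P=1$. By Lemma \ref{g2} and Theorem \ref{approx}, $\phi$ is approximable. We apply Theorem \ref{t3} c).

In case ii), the regular set is open and connected, and its complement has codimension at least $4$ (\cite{CC} \cite{CN}). So (D2) holds, and we apply Theorem \ref{t3} a).
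\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} {\rm i)}]
The parallel spinors on $\Xo$ are sums of parallel $(0,q)$-forms, and the conjugates of these are holomorphic. By \cite{GKKP}, a holomorphic $q$-form on $\Xo$ extends to any resolution of $X_0$. Canonical singularities are rational, so the space of such forms has dimension $h^q(X_0,\mathcal{O}_{X_0})$. The holomorphic volume form has constant length and is parallel. Hence $\dim P=2$. By Lemma \ref{kahler} and Theorem \ref{approx}, $\omega$ is approximable. So Theorem \ref{t3} b) shows that $E_k=\ker D_k$ is a two-dimensional space of parallel spinors, and $g_k$ is Ricci-flat.

By Lemma \ref{small} there are $\psi_k\in E_k$ converging to $\psi_0=1\in\Lambda^{0,0}$. The convergence is locally uniform, since these spinors are parallel. The real $2$-form
$$\sigma_k(v,w)=\sqrt{-1}\,\langle(v\wedge w)\cdot\psi_k,\psi_k\rangle$$
is parallel, and it converges locally to the corresponding form for $\psi_0$, which is $\omega$. So $\sigma_k$ is nondegenerate for large $k$. The polar part of the associated skew endomorphism is a parallel orthogonal complex structure $J_k$, and $F_k^*J_k$ converges to the complex structure $J$ of $\Xo$. Thus $(M_k,g_k,J_k)$ is K\"ahler.

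The spinor bundle of $M_k$ is $\bigoplus_q\Lambda^{0,q}\otimes\mathcal{K}_{M_k}^{1/2}$, and this splitting is parallel. The component of $\psi_k$ with $q=0$ is parallel, and it is nonzero for large $k$. It trivializes $\mathcal{K}_{M_k}^{1/2}$. Therefore $\mathcal{K}_{M_k}$ is trivial, and
$$D_k=\sqrt2(\db+\db^*)\quad\text{on }\bigoplus_q\Lambda^{0,q}.$$
Since $\dim\ker D_k=2$, we have $h^{0,q}(M_k)=0$ for $0<q<n$. In particular $h^{0,2}(M_k)=0$, and $M_k$ is projective by Kodaira's theorem.
\end{proof}

We turn to part ii). Let $\Phi:X_0\to\mathbb{CP}^N$ be the given embedding, and let $L=\Phi^*\mathcal{O}(1)$ with the Fubini-Study metric. By Lemma \ref{kahler}, $\Phi$ is Lipschitz. Embed $\mathbb{CP}^N$ in a Euclidean space, apply Lemma \ref{maps}, and compose with the nearest point projection. We obtain smooth uniformly Lipschitz maps
$$\Phi_k:M_k\longrightarrow\mathbb{CP}^N,$$
which agree with $\Phi$ on compact subsets of $\Xo$ for large $k$, and whose images converge to $X_0$.

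Give $L_k=\Phi_k^*\mathcal{O}(1)$ the pulled back metric and connection $\nabla$. Its curvature $R_k$ is uniformly bounded, so Lemmas \ref{moser} and \ref{compact} apply to the twisted Dirac operator $\mathcal{D}_k$. We will use the following observation several times. If a sequence of tensors on $M_k$ is uniformly bounded and tends to zero locally uniformly on $\Xo$, then its $L^p$-norms tend to zero for all $p<\infty$.

\begin{lemma}\label{hol}
For large $k$ there are $(0,1)$-forms $a_k$ on $M_k$, with $\sup|a_k|\to0$, such that $\db_k=\nabla^{0,1}+a_k$ is a holomorphic structure on $L_k$. Moreover, every $L_k$-valued $(0,1)$-form $v$ satisfies
\begin{equation}\label{gap}
\|v\|\leq C\big(\|\db_kv\|+\|\db_k^*v\|\big).
\end{equation}
\end{lemma}

\begin{proof}
The curvature of $L$ has type $(1,1)$, and $J_k\to J$. So $\|R_k^{0,2}\|_{L^p}\to0$ for all $p<\infty$. Since $R_k$ is closed, $\db R_k^{0,2}=0$. As $h^{0,2}(M_k)=0$, we can solve
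$$\db a_k=-R_k^{0,2},\qquad\db^*a_k=0.$$
Then $\db_k^2=0$. As a spinor, $a_k$ is orthogonal to $E_k$, and $D_ka_k=-\sqrt2R_k^{0,2}$. Lemma \ref{small} gives $\|a_k\|\to0$. Lemma \ref{moser} for the trivial bundle then gives $\sup|a_k|\to0$.

Suppose that (\ref{gap}) fails. Along a subsequence there are $(0,1)$-forms $v_k$ with $\|v_k\|=1$ and $\|\db_kv_k\|+\|\db_k^*v_k\|\to0$. The operator $\sqrt2(\db_k+\db_k^*)$ differs from $\mathcal{D}_k$ by a term of order zero and of size at most $C\sup|a_k|$. Hence $\|\mathcal{D}_kv_k\|\to0$. By Lemmas \ref{moser} and \ref{compact}, the $v_k$ subconverge to an $L$-valued $(0,1)$-form $v$ on $\Xo$, with $\|v\|=1$ and $(\db+\db^*)v=0$.

Let $\theta$ be the lowest eigenvalue,  relative to $\omega$, of the curvature of $L$, normalized so that $\theta>0$ on $\Xo$. It is bounded. Since $\omega$ is Ricci-flat, the Bochner-Kodaira formula gives
$$\|(\db+\db^*)w\|^2\geq\int_{\Xo}\theta\,|w|^2$$
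for smooth $L$-valued $(0,1)$-forms $w$ with compact support in $\Xo$. By Lemma \ref{compact}, $v$ is a $W^{1,2}$-limit of such forms. So $v=0$, a contradiction.
\end{proof}

\begin{lemma}\label{morphism}
For large $k$ there are holomorphic maps $\pi_k:M_k\to\mathbb{CP}^N$ such that $\sup_{M_k}d_{FS}(\pi_k,\Phi_k)\to0$.
\end{lemma}

\begin{proof}
Let $s_0,\dots,s_N$ be the sections of $L_k$ pulled back from the homogeneous coordinates. They satisfy $\sum|s_i|^2=1$ and $|\nabla s_i|\leq C$. The corresponding sections of $L$ are holomorphic, so $\|\db_ks_i\|_{L^p}\to0$ for all $p<\infty$.

By (\ref{gap}) and the Hodge theorem on $M_k$, there are sections $u_i$ with
$$\db_ku_i=\db_ks_i,\qquad\|u_i\|\leq C\|\db_ks_i\|.$$
We have $\mathcal{D}_ku_i=\sqrt2(\db_ks_i-a_ku_i)$. So Lemma \ref{moser} gives
$$\sup|u_i|\leq C\big(\|u_i\|+\|\db_ks_i\|_{L^{2m}}+\sup|a_k|\sup|u_i|\big).$$
The last term can be absorbed, and $\sup|u_i|\to0$. For large $k$ the holomorphic sections $s_i-u_i$ have no common zero, and they define $\pi_k$.
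\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} {\rm ii)}]
Normalize $\omega_{FS}$ to represent the hyperplane class, and let $d$ be the degree of $X_0$. For large $k$ the maps $\pi_k$ and $\Phi_k$ are homotopic. Since the $\Phi_k$ are uniformly Lipschitz,
$$\int_{M_k}\pi_k^*\omega_{FS}^n=\int_{M_k}\Phi_k^*\omega_{FS}^n\longrightarrow\int_{\Xo}\Phi^*\omega_{FS}^n=d.$$
These numbers are integers, so they equal $d$ for large $k$. Thus $\pi_k$ is generically finite onto an $n$-dimensional variety $Y_k$, and $\deg\pi_k\cdot\deg Y_k=d$.

The $Y_k$ converge to $X_0$ in the Hausdorff distance, and their degrees are bounded. Any limit of them in the Chow variety is therefore a positive multiple of $[X_0]$, so $\deg Y_k\geq d$ for large $k$. We conclude that $\pi_k:M_k\to Y_k$ is birational, and that $Y_k\to X_0$ as cycles.

Varieties in $\mathbb{CP}^N$ of given dimension and degree have finitely many Hilbert polynomials. So every subsequence of $Y_k$ has a further subsequence which converges to a point $W$ of the Hilbert scheme. The integral subschemes form a Zariski open set, and $W$ lies in its closure. Hence $W$ is the special fiber of a flat family over a smooth curve with integral total space. It follows that $W$ has pure dimension $n$. Its cycle is $[X_0]$, so it is generically reduced, and $W_{red}=X_0$ is normal. By Hironaka's lemma \cite[Lemma III.9.12]{Ha}, $W=X_0$. This proves that $Y_k\to X_0$ in the Hilbert scheme.

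Normality is an open condition, so $Y_k$ is normal for large $k$. The holomorphic volume form of $M_k$ descends to a nowhere vanishing form on the complement of a subset of codimension at least $2$ in $Y_k$. Hence $\mathcal{K}_{Y_k}\cong\mathcal{O}_{Y_k}$ and $\pi_k^*\mathcal{K}_{Y_k}=\mathcal{K}_{M_k}$. So $\pi_k$ is a crepant resolution, and $Y_k$ has canonical singularities. These are rational, which gives
$$H^q(Y_k,\mathcal{O}_{Y_k})=H^q(M_k,\mathcal{O}_{M_k})=0\qquad(0<q<n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
i) If no $\epsilon$ works, there is a sequence of counterexamples $M_k$ which converges to $X$. Orient $M_k$ so that $F_k$ preserves the orientation. The quasi-projective manifold $\Xo$ is exhausted by compact domains $K$ onto which it deformation retracts. They have $H^1(K,\mathbb{Z}_2)=0$, so each has a unique spin structure. Hence the sequence is spin over $X$, and Theorem \ref{t1} gives a contradiction.

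ii) In a flat projective family, the fibers near a terminal $\mathbb{Q}$-factorial one are terminal \cite{Nak} and $\mathbb{Q}$-factorial \cite[Theorem 12.1.10]{KM}. So for large $k$ the varieties $Y_k$ of Theorem \ref{t1} have both properties. By the first, the crepant resolution $\pi_k$ contracts no divisor. By the second, it is then an isomorphism. Thus $X_0$ lies in the closure of the open set of smooth varieties in the Hilbert scheme, and a general curve through it in this closure gives a smoothing.
\end{proof}

\end{document}
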